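\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\h}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\bs}{\backslash}

\title{Hyperbolic Graphs of Free Groups with Cyclic Edge Groups are Profinitely Rigid Among Themselves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A group is called profinitely rigid in a class if it is isomorphic to every group of the class that has the same profinite completion. We prove that every hyperbolic graph of free groups with cyclic edge groups is profinitely rigid in the class of all such groups. We also prove that every element of a closed hyperbolic surface group is determined, up to automorphism, by the measures it induces on finite groups.
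\end{abstract}

\section{Introduction}

M. Bridson, M. Conder and A. Reid \cite{BCR} showed that finite quotients distinguish a Fuchsian group from the other lattices of connected Lie groups. In general, a group $G$ is said to be profinitely rigid in a class if every $G'$ of the class with $\h{G'}\cong\h G$ is isomorphic to $G$. Let $\G$ be the class of hyperbolic fundamental groups of finite graphs of finitely generated free groups with cyclic (possibly trivial) edge groups. H. Wilton \cite{W1,W2} proved that free groups and surface groups are profinitely rigid in $\G$. D. Ascari and J. Fruchter \cite{AF} extended this to free products of such groups. The detection of free products and free factors by finite quotients is studied by A. Jaikin-Zapirain, H. Souza and P. Zalesskii in \cite{JSZ}.

The class $\G$ is much larger than these examples. It contains, for instance, the double of a free group along any element that is not a proper power. Our main result settles the rigidity problem for the whole class.

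\begin{thm}\label{main}
Let $G,G'\in\G$. If $\h G\cong\h{G'}$, then $G\cong G'$.
\end{thm}

In particular, two groups of $\G$ are commensurable as soon as their completions have isomorphic open subgroups. The theorem does not compare $G$ with residually finite groups outside $\G$.

There is a similar notion for elements. An element $g$ of a finitely generated group $G$ induces a measure on each finite group $Q$, namely the distribution of its image under a uniformly random homomorphism $G\to Q$. L. Hanany, C. Meiri and D. Puder \cite{HMP} call $g$ profinitely rigid if these measures determine its ${\rm Aut}(G)$-orbit. Starting from a conjecture of Amit--Vishne and Shalev on free groups, they ask in which groups all elements have this property. For surface groups, Z. Wang and X. Xu \cite{WX} recently established it for simple closed curves. We treat arbitrary curves.

\begin{thm}\label{curves}
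Let $\pi$ be the fundamental group of a closed hyperbolic surface, orientable or not, and let $g_i,h_i\in\pi$ for $1\le i\le r$. Suppose that an automorphism of $\h\pi$ takes every $g_i$ to a conjugate of $h_i$. Then so does an automorphism of $\pi$.
\end{thm}

By \cite[Section 2]{HMP}, the case $r=1$ gives

\begin{cor}
Two elements of $\pi$ induce the same measure on every finite group if and only if they lie in one ${\rm Aut}(\pi)$-orbit. Every such orbit is closed in the profinite topology.
\end{cor}

The method starts from the proof by S. Chagas and P. Zalesskii \cite{CZ} that limit groups are subgroup conjugacy separable. There a virtual retraction moves a profinite conjugator into the closure of a cyclic centralizer, where it can be controlled. We apply this scheme to an isomorphism of completions. Lemma \ref{retract} is their argument, and Lemma \ref{hall} constructs virtual retractions of modules. With these we show that on a rigid vertex group the isomorphism is discrete up to twists by closures of cyclic subgroups. A last retraction then removes the twists (Proposition \ref{vertex}).

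For free groups, the residual finiteness of modules that we use is known; see A. Garrido and A. Jaikin-Zapirain \cite{GJ}. The use of chains in profinite trees is in the spirit of L. Ribes and P. Zalesskii \cite{RZ}. Cut sets of line patterns come from C. Cashen and N. Macura \cite{CM}, and the detection of crossings of curves by homology of finite covers goes back to M. Boggi \cite{Bo}. The statements on free groups below serve as tools for Theorems \ref{main} and \ref{curves}.

Theorem \ref{main} is proved in Section 2, and Theorem \ref{curves} in Section 3.

\section{Proofs}

Throughout, $k=\mathbb F_2$ and bars denote closures. The letter $N$ denotes a normal subgroup of finite index, and ``for small $N$'' means for all $N$ inside a fixed one. For a finitely generated $kG$-module $M$ we write $M_N$ for its coinvariants and $\h M=\varprojlim M_N$. Subspaces are independent if their sum is direct.

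A group $G\in\G$ is torsion-free, virtually compact special \cite{HW,A} and locally quasiconvex \cite{BW}. Its finitely generated subgroups therefore lie in $\G$. We use the following facts.
\begin{itemize}
\item[(P1)] Finitely generated subgroups are closed in the profinite topology \cite{Ws}, so their closures in $\h G$ are their completions. Finite products of cyclic subgroups are closed \cite{M1}.
\item[(P2)] Every cyclic subgroup is a retract of a finite index subgroup \cite{M3}.
\item[(P3)] $G$ is hereditarily conjugacy separable, and $G$ and $\h G$ have the same cohomology with finite coefficients \cite{MZ}. The centralizer of $g\in G$ in $\h G$ is the closure of its centralizer in $G$ \cite[Proposition 3.2]{M2}.
\item[(P4)] Two $\h G$-conjugates of closures of maximal cyclic subgroups either coincide or intersect trivially \cite[Section 3]{WZ}.
\end{itemize}

\subsection*{Pairs}

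\begin{lem}\label{retract}
Let $C$ be a maximal cyclic subgroup of $G\in\G$, let $1\ne g\in G$ and $\gamma\in\h G$. If $\gamma^{-1}g\gamma\in\ov C$, then $\gamma\in G\ov C$.
\end{lem}

\begin{proof}
Let $\rho:U\to C$ be a retraction, with $U$ of finite index. Since $\h G=G\ov U$, we may conjugate $g$ in $G$ and assume that $\gamma\in\ov U$. Then $g\in U$. As $\ov C$ is abelian, $\gamma^{-1}g\gamma=\h\rho(\gamma^{-1}g\gamma)=\rho(g)$. By conjugacy separability $\rho(g)=x^{-1}gx$ for some $x\in G$. So $x^{-1}\gamma$ centralizes $\rho(g)$, and it lies in $\ov C$ by (P3).
\end{proof}

Hence $\ov C$ is its own normalizer, and maximal cyclic subgroups with conjugate closures are conjugate in $G$.

A \emph{pair} $(G,X)$ consists of $G\in\G$ and a union $X$ of finitely many (possibly no) conjugacy classes of maximal cyclic subgroups, called \emph{lines}. Let $C_i=\langle c_i\rangle$ represent the classes. The conjugates of the $\ov{C_i}$ form the profinite set $\h X=\bigsqcup\h G/\ov{C_i}$, which contains $X$. A splitting of the pair is a splitting of $G$ in which all lines are elliptic. The pair is \emph{indecomposable} if it has no nontrivial free splitting.

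Pairs $(G,X)$ and $(G',X')$ are \emph{companions} if $G$ and $G'$ are subgroups of one profinite group $\Phi$, which is the completion of each, and $\h X=\h{X'}$. The classes of lines then correspond bijectively, and $c_i'$ is conjugate in $\Phi$ to $c_i^{\mu_i}$ for a unique $\mu_i\in\h\Z^\times$. We call $\mu_i$ the \emph{multiplier}.

Let $D=D(G,X)$ be the relative cohomology $H^2(G,X;kG)$, viewed as a left module. The connecting map sends $k[X]=\bigoplus H^1(C_i;kG)$ to $D$. The pair is modelled on a finite aspherical $2$-complex, so $D_N=H^2(G,X;k[G/N])$. By (P3) and the five lemma, this group can be computed from $(\h G,\h X)$ with continuous cochains (see \cite{Wk} for relative profinite cohomology). Therefore
\begin{equation}\label{same}
\text{companions have the same module }\h D\text{ and the same map }\h X\to\h D.
\end{equation}

Let $G^X$ be the abstract subgroup of $\h G$ generated by $G$ and the $\ov{C_i}$. The translates of $G^XX$ partition $\h X$, and the stabilizer of $G^XX$ is $G^X$.

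\begin{lem}\label{amalgam}
$G^X$ is the amalgam of $G$ with the groups $\ov{C_i}$ along the $C_i$.
\end{lem}

\begin{proof}
Consider a reduced word $g_0c_{i_1}^{\lambda_1}g_1\cdots c_{i_m}^{\lambda_m}g_m$ with $m\ge1$ and $\lambda_j\in\h\Z\setminus\Z$. For $0<j<m$ the elements $c_{i_j}$ and $g_jc_{i_{j+1}}g_j^{-1}$ do not commute. By the big powers property \cite[Lemma 2.4]{O}, there is $B$ such that the word is nontrivial when the $\lambda_j$ are replaced by any integers of absolute value greater than $B$. Choose $n$ so that no $\lambda_j$ is congruent modulo $n$ to an integer in $[-B,B]$. Replacing the $\lambda_j$ by all integers congruent to them modulo $n$, we get a subset of $G\setminus\{1\}$. It is closed by (P1), and its closure in $\h G$ contains the value of our word. So this value is not $1$.
\end{proof}

\subsection*{Trees of modules}

Let $G\in\G$ act on a tree $T$ without inversions, with finitely many orbits and finitely generated stabilizers. Put $\h T=\varprojlim N\bs T$, with vertex set $\h V$ and edge set $\h E$. It contains $T$, and the stabilizer of $x\in T$ in $\h G$ is $\ov{G_x}$. The group $N$ maps onto $H_1(N\bs T;k)$, and if $N_1$ lies in the kernel, then $H_1(N_1\bs T;k)\to H_1(N\bs T;k)$ is zero. Hence the sequence
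\begin{equation}\label{tree}
0\longrightarrow k[[\h E]]\stackrel{\partial}{\longrightarrow}k[[\h V]]\longrightarrow k\longrightarrow0
\end{equation}
is exact. For $v,w\in\h V$ let $[v,w]$ be the unique chain with boundary $v+w$. By (\ref{tree}), $\h T$ is a forest when regarded as an ordinary graph. The word \emph{component} always refers to this ordinary graph.

A \emph{tree of modules} is a $G$-equivariant family of vector spaces $M_x$, $x\in T$, with maps $M_e\to M_v$ for the endpoints $v$ of each edge $e$. We require that $M_e$ is finite, that $M_v$ is finitely generated over $kG_v$, and that $M_e\to\h{M_v}$ is injective. The associated module $M$ is the cokernel of $\bigoplus M_e\to\bigoplus M_v$.

\begin{lem}\label{hall}
For every vertex $v$ of $T$ the map $\h{M_v}\to\h M$ is injective.
\end{lem}

\begin{proof}
For small $N$, each $M_e$ is fixed by $N\cap G_e$ and embeds in $(M_w)_{N\cap G_w}$ for both endpoints $w$. We obtain a system of finite vector spaces on the finite graph $N\bs T$, with injective edge maps. Embed all its vertex spaces in one finite vector space $W$. Each edge then gives a partial isomorphism of $W$, which we extend to an automorphism.

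This defines an action of $N$ on $W$ through $\pi_1(N\bs T)$, and an $N$-equivariant map $M\to W$ that induces an injection on $(M_v)_{N\cap G_v}$. The map factors through some $M_{N_1}$. So the kernel of $\h{M_v}\to\h M$ has zero image in $(M_v)_{N\cap G_v}$. By (P1) the subgroups $N\cap G_v$ are cofinal in $G_v$, and the lemma follows.
\end{proof}

The image $M_{x,N}$ of $M_x$ in $M_N$ depends only on the image of $x$ in $N\bs T$. We can thus define $\h M_x=\varprojlim M_{x,N}\subseteq\h M$ for all $x\in\h T$. For $0\ne u\in\h M$ let $T_N(u)$ be the subgraph of $N\bs T$ formed by those $x$ for which $M_{x,N}$ contains the image of $u$. Put
$$T(u)=\varprojlim T_N(u)=\{x\in\h T\mid u\in\h M_x\}.$$

The next proposition is the central step.

\begin{pro}\label{flow}
\begin{itemize}
\item[(a)] For small $N$, the images of any two vertices of $T(u)$ are joined by a path in $T_N(u)$.
\item[(b)] Suppose that $\h V$ is partitioned into blocks so that the vertices of each $T(u)$ lie in one block. Then the subspaces $\sum_{v\in b}\h M_v$, one for each block $b$, are independent.
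\item[(c)] Let $u\neq0$ be fixed by a closed subgroup $Z$ isomorphic to the $2$-adic integers. Suppose that the set $E_Z$ of edges of $\h T$ with nontrivial stabilizer in $Z$ is finite, and that these edges have a common endpoint. Then $u$ lies in a single $\h M_v$, or in the sum of the $\h M_w$ over the endpoints $w$ of the edges in $E_Z$.
\end{itemize}
\end{pro}

\begin{proof}
For $i=0,1$ let $K_i=\varprojlim C_i(N\bs T;M_N)$, with the diagonal action of $\h G$. Let $L_i\subseteq K_i$ be the limit of the chains whose coefficient at each $x$ lies in $M_{x,N}$. Summation of coefficients gives exact sequences
$$0\to K_1\to K_0\to\h M\to0,\qquad L_1\to L_0\to\h M\to0.$$
The first is exact for the same reason as (\ref{tree}). The second is exact at each level $N$, by the definition of $M$.

Let $u_1,\dots,u_m$ be nonzero vectors with $u_i\in\h M_{v_i}$ and $\sum u_i=0$, and let $U$ be their span, a finite set. Then $\sum v_i\otimes u_i=\partial\xi$ for some $\xi\in L_1$. Since $\partial$ is injective, $\xi=\sum[v_1,v_i]\otimes u_i$. Take $N$ so small that $U$ embeds in $M_N$. Every nonzero coefficient of $\xi_N$ is then the image of some $u\in U$, and the edge carrying it lies in $T_N(u)$. With $m=2$ this proves (a).

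For (b), fix a block $b$. Let $Y_N$ be the union of the $T_N(u)$ over those nonzero $u\in U$ for which $T(u)$ meets $b$. By compactness, for small $N$ it is disjoint from $T_N(u)$ for all other nonzero $u\in U$. So an edge in the support of $\xi_N$ has both endpoints in $Y_N$ or neither. Adding the coefficients of $\partial\xi_N$ over $Y_N$ gives $\sum_{v_i\in b}u_i=0$.

For (c), we may assume that $T(u)$ is empty, so that some $T_N(u)$ is empty. Replace $Z$ by $Z\cap\ov N$ and let $\nu$ generate it. By the two exact sequences, for each vertex $v$ there is a unique $\eta_v\in K_1/L_1$ with $\partial\eta_v\equiv v\otimes u$ modulo $L_0$. Uniqueness gives $\nu\eta_v+\eta_v\equiv[v,\nu v]\otimes u$.

For each edge $e$ of $N\bs T$ choose a linear form on $M_N$ that vanishes on $M_{e,N}$ but not on $u$. These forms define an $\ov N$-equivariant map $K_1/L_1\to k[[\h E]]$, which takes $[v,\nu v]\otimes u$ to $[v,\nu v]$. If $\zeta$ is the image of $\eta_v$, then $v+\partial\zeta$ is $Z$-invariant and has coefficient sum $1$. Thus in every $N_1\bs T$ the pro-$2$ group $Z$ preserves a set with an odd number of vertices, and fixes one of them. By compactness $Z$ fixes a vertex of $\h T$. Let $v$ be such a vertex; if $E_Z\ne\emptyset$, shrink $Z$ and take for $v$ the common endpoint. Now $\eta_v$ is $Z$-invariant.

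Let $e$ be an edge of some $N_1\bs T$ outside the image of $E_Z$. The group $Z\cap\ov{N_1}$ acts trivially on $M_{N_1}$ and has no fixed point in the fibre of $\h T$ over $e$. For small $N_2$ it therefore has only orbits of even size on the edges of $N_2\bs T$ over $e$. The coefficients of $\eta_v$ at these edges, read in $M_{N_1}/M_{e,N_1}$, are constant on orbits. Their sum, which is the coefficient at $e$, is zero. By compactness, $\eta_v\equiv\sum_{e\in E_Z}e\otimes y_e$ for some $y_e\in\h M$. The finite chain $v\otimes u+\sum\partial e\otimes y_e$ lies in $L_0$, so its coefficient at each vertex $w$ lies in $\h M_w$. These coefficients add up to $u$.
\end{proof}

\begin{cor}\label{free}
Let $F$ be a finitely generated free group and $M$ a finitely presented $kF$-module. Write $F_u$ for the stabilizer of $u\in M$.
\begin{itemize}
\item[(a)] $M$ embeds in $\h M$.
\item[(b)] If $u,u'\in M$ are nonzero, $\gamma\in\h F$ and $\gamma u=u'$, then $\gamma\in F\,\ov{F_u}$.
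\item[(c)] Let $\Gamma$ be an abstract subgroup of $\h F$ containing $F$ and all $\ov{F_u}$ with $u\ne0$. Then the spans of the sets $\gamma\Gamma M$, for $\gamma\Gamma\in\h F/\Gamma$, are independent.
\end{itemize}
\end{cor}

\begin{proof}
Fix a presentation of $M$ with generators $m_j$, whose relations involve only elements of a ball $B\subset F$. Let $V\subseteq M$ be spanned by the $Bm_j$. On the Cayley tree put $M_g=gV$, and $M_e=gV\cap g'V$ for an edge $e$ from $g$ to $g'$. In the associated module, the vector $gm_j$ of $M_1$ is the $g$-translate of the vector $m_j$ of $M_1$, by induction on the length of $g\in B$. So this module is generated by the $m_j$ and satisfies the relations of $M$, and hence equals $M$. Enlarging $B$, we can make $V$ contain any given finite set. Thus (a) follows from Lemma \ref{hall}.

For (b), let $u,u'\in V$ and take $N$ so small that $V$ embeds in $M_N$. The vertices $1$ and $\gamma$ lie in $T(u')$, so their images are joined in $T_N(u')$. Lift the path to a path $1=g_0,\dots,g_n$ of the Cayley tree. Since each $g_jV$ embeds in $M_N$, induction gives $u'\in g_jV$ for all $j$. The vectors $g_n^{-1}u'$ and $u$ of $V$ have the same image in $M_N$, so $g_nu=u'$. As $g_n\equiv\gamma$ modulo $\ov N$, the element $\gamma$ lies in the closure of the coset $\{g\in F\mid gu=u'\}$ of $F_u$.

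By (b), the vertices of any $T(u)$ lie in one coset $\gamma\Gamma$. So (c) follows from Proposition \ref{flow}(b).
\end{proof}

\subsection*{Free pairs}

Let $(F,X)$ be a pair with $F$ free and not cyclic. Each line has two endpoints in $\partial F$. For a clopen set $A\subseteq\partial F$, the \emph{cut} $\delta A$ is the finite set of lines with exactly one endpoint in $A$. Since $H^1(F;kF)$ is the module of locally constant functions on $\partial F$ modulo constants, $D(F,X)$ is the quotient of $k[X]$ by the cuts. These are spanned by the sets $Y_e$ of lines whose axes contain an edge $e$ of a Cayley tree. In particular $D(F,X)$ is finitely presented.

\begin{lem}\label{white}
Let $(F,X)$ be indecomposable. For a suitable basis, every $Y_e$ has at least two elements and no nonempty proper subset of it is a cut. Moreover, any two lines are joined by a chain of sets $Y_e$ in which consecutive sets intersect.
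\end{lem}

\begin{proof}
By Whitehead's lemma \cite{S}, for some basis the Whitehead graph is connected and has no cut vertex. Its vertices are the edges of the tree at a given vertex, and its edges are the axes through that vertex. This gives $|Y_e|\ge2$ and the last assertion.

Let $\delta A\subseteq Y_e$. We claim that $1_A$ is constant on the boundary of every half-tree not containing $e$. This holds for half-trees far from $e$. If it holds for the half-trees issuing from a vertex in the directions away from $e$, then the constants agree, because the Whitehead graph stays connected when the direction towards $e$ is removed. The claim follows by induction, and so $\delta A$ is $\emptyset$ or $Y_e$.
\end{proof}

In particular no single line is a cut, so lines are nonzero in $D(F,X)$.

The pair is a \emph{surface pair} if $F$ is the fundamental group of a compact surface and $X$ consists of its boundary subgroups. The \emph{decomposition space} is obtained from $\partial F$ by identifying the two endpoints of each line. Following \cite{C}, the pair is \emph{rigid} if this space is connected and remains so after the removal of any one or two points.

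\begin{lem}\label{rigid}
Let $(F,X)$ be rigid. The stabilizer of every nonzero vector of $D$ is contained in a line, and the map $\h X\to\h D$ is injective.
\end{lem}

\begin{proof}
Suppose that $g$ lies in no line and fixes the class of $a\in k[X]$, say $ga+a=\delta A$. Replacing $g$ by $g^2$ and $A$ by the symmetric difference of $A$ and $gA$, we may assume that $A$ contains neither fixed point $g^\pm$ of $g$. The sum $\theta=\sum_{n\in\Z}1_{g^nA}$ is locally finite on $\partial F\setminus\{g^\pm\}$. It takes equal values at the two endpoints of each line, since $\sum_n(g^{n+1}a+g^na)$ telescopes. By rigidity $\theta$ is constant. Hence $\sum_{n\ge0}1_{g^nA}$ is constant near $g^+$ and near $g^-$, and it defines a clopen set whose cut is $a$. So the class of $a$ is zero.

Thus every element of the stabilizer of a nonzero vector lies in a line. A non-cyclic subgroup of $F$ is not covered by finitely many conjugacy classes of cyclic subgroups, so the first assertion follows.

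If two points of $\h X$ have the same image in $\h D$, we may assume that one of them lies in $X$. By Corollary \ref{free}(b) so does the other. If they were distinct they would form a cut, and removing them would disconnect the decomposition space.
\end{proof}

\begin{pro}\label{vertex}
Let $(F,X)$ and $(F',X')$ be indecomposable companion pairs of non-cyclic free groups, with multipliers $\mu_i$.
\begin{itemize}
\item[(a)] If $(F,X)$ is rigid, then all $\mu_i=\pm1$, and some isomorphism $F'\to F$ takes each $c_i'$ to a conjugate of $c_i^{\mu_i}$.
\item[(b)] If $(F,X)$ is a surface pair, then the $\mu_i$ agree up to sign. Whenever $\mu_i=\varepsilon_i\lambda$ with $\varepsilon_i=\pm1$, some isomorphism $F'\to F$ takes each $c_i'$ to a conjugate of $c_i^{\varepsilon_i}$.
\end{itemize}
\end{pro}

\begin{proof}
Choose a basis of $F'$ as in Lemma \ref{white}, with corresponding cuts $Y'_e$. By (\ref{same}) and Corollary \ref{free}(a), a finite subset of $X'$ is a cut if and only if its sum vanishes in $\h D$.

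\smallskip
(a) By Lemma \ref{rigid} and Corollary \ref{free}(c), the translates of $F^XX$ span independent subspaces of $\h D$. So $Y_e'$ meets each translate in a cut, and hence lies in one translate. By Lemma \ref{white} all of $X'$ lies in one translate. After conjugating $F'$, we have $F'\le F^X$ and $c_i'=\gamma_ic_i^{\mu_i}\gamma_i^{-1}$ with $\gamma_i\in F^X$.

Let $F'$ act on the Bass--Serre tree of the amalgam in Lemma \ref{amalgam}. The element $c_i'$ fixes the vertex $z=\gamma_i\ov{C_i}$, and the edges at $z$ have stabilizer $C_i'\cap\gamma_iC_i\gamma_i^{-1}$. If $\mu_i\ne\pm1$, then no nonzero integer multiple of the unit $\mu_i$ is an integer, so this intersection is trivial. Take $g\in F'$ with $gz\ne z$, and collapse all edges outside the orbit of the first edge on the path from $z$ to $gz$. The elements $c_i'$ and $gc_i'g^{-1}$ have no common fixed point in the resulting tree, so we get a nontrivial free splitting of $(F',X')$. This contradiction shows that $\mu_i=\pm1$.

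There are finitely generated groups $C_i\le A_i\le\ov{C_i}$ such that $F'$ and all $\gamma_i$ lie in $L=\langle F,A_1,A_2,\dots\rangle$, which is again an amalgam. Since $\h\Z/\Z$ is torsion-free, $C_i$ is a direct summand of the free abelian group $A_i$. Given $N\lhd F$, send a basis of a complement to elements of $C_i$ congruent to it modulo $\ov N$. This defines a retraction $L\to F$ which is congruent to the identity modulo $\ov N$. Its restriction $f:F'\to F$ takes $c_i'$ to a conjugate of $c_i^{\mu_i}$, and $f(F')N=F$.

The groups $F$ and $F'$ have the same rank. If $N\le F^2[F,F]$, then $f(F')$ has that rank too, so $f$ is injective. As $(F',X')$ is indecomposable, the loops representing the $f(c_i')$ cover the Stallings core graph of $f(F')$. The number of its edges is therefore at most the sum of the lengths of the $c_i$. So $f(F')$ is conjugate to a member of a finite list of finitely generated subgroups, independent of $N$. By (P1), for small $N$ no proper subgroup on the list maps onto $F/N$. Then $f$ is an isomorphism.

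\smallskip
(b) An arc joining two boundary lines of the universal cover shows that any two lines of $X$ form a cut. So all points of $\h X$ have the same image in $\h D$, and any two lines of $X'$ form a cut. By Lemma \ref{white}, $|Y_e'|=2$ for all $e$, and the Whitehead graph is a circle. Attaching annuli to the rose along the $c_i'$ now gives a surface, so $(F',X')$ is a surface pair.

Take an open normal subgroup of $\Phi$ for which the covers of both surfaces are orientable. Let $b_x$ and $b_x'$ be the classes of corresponding boundary components in its abelianization. Then $b_x'=\mu_ib_x$ if $x$ lies over the $i$-th class. Every $\h\Z$-linear relation among the $b_x$ is a multiple of one relation $\sum\pm b_x=0$, and the $b_x'$ satisfy a relation $\sum\pm b_x'=0$. Hence the $\mu_i$ agree up to sign.

Replace $c_i$ by $c_i^{\varepsilon_i}$, so that all multipliers equal $\lambda$. A signed sum $\sum\pm c_i$ vanishes in homology if and only if the same signed sum of the $c_i'$ does. This happens exactly when the surface is orientable and the signs give a boundary orientation. The surfaces also have the same Euler characteristic and the same number of boundary components. By the classification of surfaces, some homeomorphism matches their labelled, oriented boundary curves.
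\end{proof}

\subsection*{Graphs of free groups}

Call a pair $(G,X)$ \emph{admissible} if $G$ is not cyclic, the pair is indecomposable, and it splits as a finite graph of finitely generated free groups with cyclic edge groups. For example, $(G,\emptyset)$ is admissible for every one-ended $G\in\G$.

\begin{lem}\label{jsj}
If $(G,X)$ is admissible, then $G$ acts with finitely many orbits on a bipartite tree $T$, with vertex set $V_0\sqcup V_1$, such that:
\begin{itemize}
\item[(T1)] The map $z\mapsto G_z$ identifies $V_0$ with a set of maximal cyclic subgroups containing $X$. Edge stabilizers are nontrivial, and all leaves belong to $X$.
\item[(T2)] For $v\in V_1$ the group $G_v$ is free of finite rank at least $2$. With the set $X_v$ of stabilizers of edges at $v$, it forms an indecomposable pair.
\end{itemize}
Unless $G$ is a closed surface group and $X=\emptyset$, we can also arrange:
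\begin{itemize}
\item[(T3)] Each $(G_v,X_v)$ is rigid or a surface pair. No vertex of $V_0\setminus X$ has exactly two neighbours, both of surface type.
\end{itemize}
\end{lem}

\begin{proof}
Take a minimal splitting as in the definition; its edge groups are infinite. Let $V_1$ be the set of vertices of its tree with non-cyclic stabilizer. Let $V_0$ consist of the lines and of the maximal cyclic subgroups containing an edge stabilizer. Join $z\in V_0$ to $v\in V_1$ when $z\cap G_v\ne1$. This is the tree of cylinders \cite{GL}, with a leaf added for each line that contains no edge stabilizer. It satisfies (T1). It satisfies (T2) because a free splitting of $(G_v,X_v)$ would give one of $(G,X)$.

Cashen's relative JSJ theorem \cite[Section 4]{C} says that an indecomposable free pair has a minimal (possibly trivial) splitting over infinite cyclic groups in which every non-cyclic vertex group, with the induced lines, is rigid or a surface pair. Refine the original splitting by these splittings of the $(G_v,X_v)$, and repeat the construction above. Finally, collapse the edges at all vertices that violate the second condition of (T3). This glues surfaces along pairs of boundary components or attaches M\"obius bands to them. The new surfaces have boundary, except in the excluded case.
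\end{proof}

Vertices of $V_0$ have finite valence. Identify $X_v$ with the set of edges at $v$. The Mayer--Vietoris sequence shows that $D(G,X)$ is the quotient of $k[E(T)]$ by the cuts of all the pairs $(G_v,X_v)$ and by the sums $\sigma_z$ of the edges at $z$, for $z\in V_0\setminus X$. The image of a line $z\in X$ is $\sigma_z$.

Thus $D$ is the module associated with the following tree of modules. We put $D_e=ke$ and $D_v=D(G_v,X_v)$ for $v\in V_1$. For $z\in V_0$, the space $D_z$ has the edges at $z$ as a basis if $z\in X$, and is the quotient of that space by $\sigma_z$ otherwise. The edge maps are injective by (T1), Lemma \ref{white} and Corollary \ref{free}(a).

\begin{lem}\label{link}
Let $T$ satisfy {\rm(T1)} and {\rm(T2)}. The edges of $T$ and the lines of $X$ have nonzero images in $\h D$. If each of these images lies in some member of a family of independent subspaces, then all lie in the same member.
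\end{lem}

\begin{proof}
Consider the sets of edges at $v\in V_1$ given by Lemma \ref{white}. For each $z\in V_0$, consider also the set of edges at $z$, together with $z$ itself if $z\in X$. By Lemma \ref{hall} and Corollary \ref{free}(a), each of these sets has sum zero in $\h D$, while no nonempty proper subset does. Each has at least two elements. So its elements are nonzero and lie in one member of the family. Any two edges or lines are joined by a chain of such sets.
\end{proof}

In the next two lemmas, $(G,X)$ and $(G',X')$ are admissible companions in $\Phi$, and $T$ is a $G$-tree satisfying (T1)--(T3). We regard $X'\subseteq\h X$ as a set of vertices of $\h T$.

\begin{lem}\label{component}
$G'$ preserves a component of $\h T$ that contains $X'$.
\end{lem}

\begin{proof}
Call a vertex \emph{transparent} if it is of surface type or is a vertex of $V_0\setminus X$ of valence two, and \emph{opaque} otherwise. These labels pass to $N\bs T$ and to $\h T$. By (T3), a connected set of transparent vertices of $N\bs T$ has diameter at most $2$. By Lemmas \ref{hall} and \ref{rigid}, distinct edges at an opaque vertex of $\h T$ have distinct images in $\h D$. So at most one of them lies in a given $T(u)$.

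Let $x,y$ be vertices of $T(u)$ and fix $N$. By compactness, for small $N_1$, two edges of $T_{N_1}(u)$ that meet at an opaque vertex have the same image in $N\bs T$. By Proposition \ref{flow}(a), the images of $x$ and $y$ are joined in $T_{N_1}(u)$. The projection of this path to $N\bs T$ backtracks at every opaque interior vertex. Removing these backtracks leaves a path with transparent interior, so the images of $x$ and $y$ are at distance at most $4$. This holds for all $N$, and hence $x$ and $y$ lie in one component of $\h T$. By Proposition \ref{flow}(b), the subspaces $\h D_K=\sum_{v\in K}\h D_v$, for the components $K$ of $\h T$, are independent.

Now take a $G'$-tree satisfying (T1) and (T2). By (\ref{same}), each of its edges gives a vector of $\h D$. This vector is fixed by a copy of $\h\Z$, hence by a copy $Z$ of the $2$-adic integers. By (P4), all edges in $E_Z$ have the same endpoint of cyclic type, so Proposition \ref{flow}(c) applies. The vector therefore lies in some $\h D_K$. The image of a line $z\in X'$ lies in $\h D_z$. By Lemma \ref{link}, one component $K$ serves for all these nonzero vectors. It contains $X'$, and it is $G'$-invariant because $G'$ permutes the vectors.
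\end{proof}

Let $T'$ be a minimal $G'$-invariant subtree of this component containing $X'$. It has finitely many orbits. Its edge stabilizers are abelian, hence cyclic, and so its vertex stabilizers are finitely generated.

\begin{lem}\label{match}
The inclusion $T'\subseteq\h T$ induces an isomorphism $\h{T'}\to\h T$. Thus $G'\bs T'=G\bs T$, and $\ov{G'_x}=\Phi_x$ for all $x\in T'$.
\end{lem}

\begin{proof}
Let $E_0$ be the union of the $\Phi$-orbits of the edges of $T'$, and let $x$ be a vertex of $T'$. The closed submodule $\partial k[[E_0]]$ contains $x+y$ for all $y\in G'x\cup X'$. By density it contains $y+y'$ for all $y,y'\in\Phi x\cup\h X$. By (\ref{tree}), all geodesics of $T$ between such vertices lie in $E_0$. These geodesics cover $T$, because the action is cocompact and all leaves are lines. Hence $E_0=\h E$.

Every edge of $T'$ has nontrivial stabilizer in $G'$. Otherwise, collapse the edges outside its orbit. Since $(G',X')$ is indecomposable, $G'$ fixes a vertex of the resulting tree, and this is the only vertex fixed by any line. Its preimage is a proper invariant subtree containing $X'$, which contradicts minimality.

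Let $z\in T'$ be a vertex of cyclic type, and let $C'$ be the maximal cyclic subgroup of $G'$ containing $G'_z\ne1$. By (P3), the abelian group $\Phi_z$ lies in $\ov{C'}$. It is also its own centralizer. So $\Phi_z=\ov{C'}$ and $G_z'=C'$. For an edge $e$ of $T'$ at $z$, the group $\Phi_e$ is open in $\Phi_z$; hence $\ov{G_e'}=\Phi_e$ and $\Phi_z=C'\Phi_e$.

If $\gamma z\in T'$ with $\gamma\in\Phi$, then $\gamma\ov{C'}\gamma^{-1}$ meets $G'$ nontrivially, and Lemma \ref{retract} gives $\gamma z\in G'z$. It follows that edges of $T'$ in one $\Phi$-orbit lie in one $G'$-orbit. Thus $\h{T'}\to\h T$ is bijective on edges. The five lemma, applied to the sequences (\ref{tree}) for the two trees, shows that it is bijective on vertices.
\end{proof}

\begin{thm}\label{relative}
Let $(G,X)$ and $(G',X')$ be admissible companions. Then $G'\cong G$. If all multipliers are $1$, the isomorphism can be chosen to take each $c_i'$ to a conjugate of $c_i$.
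\end{thm}

\begin{proof}
Closed surface groups are distinguished from one another by their abelianizations. So, exchanging the pairs if necessary, we may assume that $T$ satisfies (T1)--(T3). By Lemma \ref{match}, $G$ and $G'$ are fundamental groups of graphs of groups with the same underlying graph.

Let $v\in T'$ be of non-cyclic type. The group $G_v'\in\G$ has the same completion as a free group, so it is free by \cite[Corollary D]{W1}. The stabilizers of the edges at $v$ are maximal cyclic in $G'_v$, and they are distinct by (P4). They define a pair $(G_v',X_v')$, which is indecomposable because $(G',X')$ is. By Lemma \ref{match}, a conjugate of it is a companion of the corresponding vertex pair of $T$.

For each cyclic vertex $z$ of the quotient graph, choose generators $c_z,c_z'$ of the two vertex groups, and let $\mu_z$ be the multiplier. An edge group at $z$ has the same index $d$ on both sides. Its generators $c_z^d$ and $(c_z')^d$ again have multiplier $\mu_z$. By Proposition \ref{vertex} and the connectedness of the graph, $\mu_z=\varepsilon_z\lambda$ for one $\lambda\in\h\Z^\times$ and some signs $\varepsilon_z$. We can take $\lambda=1$ if there is a rigid vertex or if some $\mu_z=1$.

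Map $c_z'$ to $c_z^{\varepsilon_z}$, and map the non-cyclic vertex groups by the isomorphisms of Proposition \ref{vertex}. These maps agree on the edge groups up to conjugation in the vertex groups. So they give an isomorphism of graphs of groups, and hence an isomorphism $G'\to G$. If all multipliers of the pairs are $1$, then $\varepsilon_z=1$ at the lines, with $c_i$ and $c'_i$ as generators.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.}
Identify the two completions with $\Phi$. Write
$$G=A_1*\dots*A_s*F_0,\qquad G'=A_1'*\dots*A_t'*F_0',$$
with $A_j,A_j'$ one-ended and $F_0,F'_0$ free. Take a Grushko tree for $G$, with trivial edge stabilizers and with vertex stabilizers trivial or conjugate to the $A_j$. Then $D=D(G,\emptyset)$ is associated with the tree of modules $D_e=0$, $D_v=D(G_v,\emptyset)$. By Proposition \ref{flow}(a), each $T(u)$ has at most one vertex. By parts (b) and (c), the subspaces $\h D_v$ are independent, and every vector fixed by a copy of $\h\Z$ lies in one of them.

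In the same way $G'$ gives independent subspaces $\h D'_w$ of the same module $\h D$. The module $\h{D(A_j',\emptyset)}$ embeds in $\h D$ by Lemma \ref{hall}. It is nonzero, and it is the closed span of the edges of a tree for $A'_j$ as in Lemma \ref{jsj}. By Lemma \ref{link} it lies in a single $\h D_v$. So every nonzero $\h D_w'$ is contained in some $\h D_v$, and conversely. By independence, the two families of nonzero subspaces coincide.

The stabilizers of these subspaces are the conjugates of the $\ov{A_j}$, and also the conjugates of the $\ov{A_j'}$. Comparing orbits, we get $s=t$ and, after renumbering, $\h{A_j}\cong\h{A_j'}$. Theorem \ref{relative} gives $A_j\cong A_j'$. Finally, $F_0$ and $F_0'$ have the same rank, since $G$ and $G'$ have isomorphic abelianizations. \qed

\section{Surface groups}

We now prove Theorem \ref{curves}. Let $\varphi$ be the given automorphism, and put $\Phi=\h\pi$, $G=\pi$, $G'=\varphi^{-1}(\pi)$ and $g_i'=\varphi^{-1}(h_i)$. We need an isomorphism $G'\to G$ taking each $g_i'$ to a conjugate of $g_i$.

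Discard the trivial elements, and write $g_i=c_i^{n_i}$ and $g_i'=(c_i')^{n_i'}$, where $n_i,n_i'>0$ and $c_i,c_i'$ generate maximal cyclic subgroups. The conjugates of these subgroups form sets of lines $X$ and $X'$. Their closures are the centralizers of the conjugates of the $g_i$ and $g_i'$, so $(G,X)$ and $(G',X')$ are companions. The multiplier satisfies $\mu_in_i'=n_i$, whence $n_i=n_i'$ and $\mu_i=1$. By conjugacy separability, $c_i$ is conjugate to $c_j^{\pm1}$ in $G$ exactly when $c_i'$ is conjugate to $(c_j')^{\pm1}$ in $G'$. So we may remove repetitions, and it suffices to match the $c_i'$ with the $c_i$.

If both pairs have a nontrivial splitting over a cyclic group, then both are admissible, because subgroups of infinite index in surface groups are free. In this case Theorem \ref{relative} finishes the proof. By symmetry, we may therefore assume that $(G',X')$ has no such splitting. The closed geodesics representing $X'$ then cut the surface into discs. Consequently any two lines of $X'$ are joined by a chain of lines in which consecutive axes cross in the hyperbolic plane.

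Crossing can be defined in terms of $\Phi$. For an open subgroup $U$, the mod $2$ intersection form on $H_1(U;k)$ is determined by the cup product on $H^1(U;k)$, by (P3). Say that $m\in\h X$ \emph{crosses} $\ell\in\h X$, where $m\ne\ell$, if for all sufficiently small open $U\ge\Phi_\ell$ the classes of generators of $\Phi_\ell$ and $U\cap\Phi_m$ have odd intersection. This relation is $\Phi$-invariant, and it is the same for both pairs.

\begin{lem}\label{cross}
Let $\ell\in X$. A point of $\h X\setminus\{\ell\}$ crosses $\ell$ if and only if it is a $\Phi_\ell$-translate of a line of $X$ whose axis crosses that of $\ell$.
\end{lem}

\begin{proof}
The lines whose axes cross that of $\ell$ form finitely many $G_\ell$-orbits, with representatives $m_1,\dots,m_p$. Double cosets of cyclic subgroups are closed by (P1), so the orbits $\Phi_\ell m_j$ are distinct. Let $m\ne\ell$. For small $U$, the orbit $Um$ does not contain $\ell$, and it contains $m_j$ only if $m\in\Phi_\ell m_j$. In the cover corresponding to $U$, the two classes are represented by distinct closed geodesics. These meet in as many points as there are indices $j$ with $m_j\in Um$. This number is $1$ if $m$ lies in one of the orbits $\Phi_\ell m_j$, and $0$ otherwise.
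\end{proof}

By the lemma, two crossing points of $\h X$ lie in the same translate of $G^XX$. By the lemma for $(G',X')$, all of $X'$ lies in one such translate. After a conjugation, $G'\le G^X$.

Now $G'$ acts on the Bass--Serre tree of Lemma \ref{amalgam}, with cyclic edge stabilizers and with its lines elliptic. By our assumption it fixes a vertex. Being non-abelian, it lies in $\gamma G\gamma^{-1}$ for some $\gamma\in\Phi$. It is finitely generated and dense, so $G'=\gamma G\gamma^{-1}$ by (P1). Conjugation by $\gamma^{-1}$ is thus an isomorphism $G'\to G$. The image of $c_i'$ is conjugate to $c_i$ in $\Phi$, and hence in $G$ by (P3). This proves Theorem \ref{curves}. \qed

\end{document}
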